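\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\lspan}{span}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\title[Highest weights of the determinant orbit closure]
{Almost all partitions occur in the orbit closure of the determinant}
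\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n\geq 3$, a partition with at most $n^2$ parts and size divisible by $n$ occurs in the coordinate ring of the orbit closure of the $n\times n$ determinant as soon as its first three gaps and its last part are at least $n^{12}$. We also prove that every partition with at most $n^2$ parts has a multiple that occurs. This determines the moment polytope of the determinant and the saturation of its monoid of highest weights, and it settles a conjecture of Ikenmeyer. Examples show that the hypotheses on the third gap and on the last part cannot be dropped.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the closure $\Det_n$ of the $\GL_{n^2}$-orbit of the $n\times n$ determinant in the space of complex forms of degree $n$, and the monoid $S(\Det_n)$ of highest weights of its coordinate ring. Every element of $S(\Det_n)$ is a partition $\lambda$ with at most $n^2$ parts whose size $|\lambda|$ is divisible by $n$. We show that the converse holds away from four walls of the Weyl chamber.

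\begin{theorem}[Main Result]\label{T:main}
Suppose $n\geq 3$, and let $\lambda$ be a partition with exactly $k\leq n^2$ non-zero parts and with $|\lambda|$ divisible by $n$. If
\[
\lambda_i-\lambda_{i+1}\geq n^{12}\qquad\text{for every } i\in\{1,2,3,k\} \text{ with } i\leq k,
\]
then $\lambda\in S(\Det_n)$.
\end{theorem}

In particular, for fixed $n$, the proportion of partitions of $nd$ with at most $n^2$ parts that occur tends to $1$ as $d\to\infty$.

The interest in $S(\Det_n)$ comes from the approach of Mulmuley and Sohoni to the permanent versus determinant problem; see \cite{MuS,BHI}. Kumar \cite{Kumar} showed that if $n$ is even and the Alon--Tarsi conjecture holds in order $n$, then $n\lambda\in S(\Det_n)$ for all $\lambda$ with at most $n$ parts. B\"urgisser, H\"uttenhain and Ikenmeyer \cite{BHI} showed that, for $n\geq 3$, the saturation of $S(\Det_n)$ contains every partition with at most $n$ parts and size divisible by $n$. Both proofs degenerate the determinant to the monomial $x_1\cdots x_n$, and so cannot reach partitions with more than $n$ parts. The theorem of B\"urgisser, Ikenmeyer and Panova \cite{BIP} that there are no occurrence obstructions deals with partitions having at most $m^2+1$ parts, where $n\geq m^{25}$.

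In place of the monomial, we use the restrictions of the determinant to subspaces spanned by clock-and-shift matrices. We call them \emph{clock-and-shift sections}. They exist in any number $k\leq n^2$ of variables, and they are semistable because $(\ZZ/n)^2$ acts on the variables without multiplicities. The Brian\c{c}on--Skoda theorem turns this qualitative fact into highest weights at bounded distance from any rectangle. We then move the discrepancy into the first three rows, using a frame of covariants that depends on only three vectors.

The semistability of clock-and-shift sections also gives information on the walls that Theorem \ref{T:main} leaves out. Recall that the \emph{saturation} of a submonoid of $\ZZ^N$ is the intersection of the group and the rational cone that it generates.

\begin{theorem}[Saturation]\label{T:saturation}
Suppose $n\geq 3$. Every partition with at most $n^2$ parts has a positive multiple in $S(\Det_n)$, and $S(\Det_n)$ generates the group
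\[
\Lambda=\{\lambda\in\ZZ^{n^2} : \textstyle\sum_i\lambda_i\equiv 0 \bmod n\}.
\]
Hence the saturation of $S(\Det_n)$ consists of all partitions in $\Lambda$.
\end{theorem}

Ikenmeyer conjectured that $\Lambda$ is generated by the polynomial highest weights of the coordinate ring of the \emph{orbit} of the determinant; see \cite[Conjecture 9.2.3]{Ik} and \cite[Section 1.1]{BHI}. These weights lie in $\Lambda$ and include $S(\Det_n)$, so the conjecture follows. For the orbit, the statement about multiples is due to B\"urgisser, Christandl and Ikenmeyer \cite{BCI}, whose construction also uses clock-and-shift matrices. For the orbit closure, it says that the moment polytope of the determinant is as large as possible. Thus no form of degree $n$ in $n^2$ variables can be excluded from $\Det_n$ by comparing moment polytopes. By contrast, the moment polytope of the matrix multiplication tensor is not maximal \cite{vdB}.

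It is natural to ask whether the hypotheses of Theorem \ref{T:main} can be shortened. Would two long gaps at the top be enough? Can the last part be arbitrary? We will see that in general neither is the case.

In Section \ref{S:sections}, we prove that clock-and-shift sections are semistable and apply the Brian\c{c}on--Skoda theorem to them. In Section \ref{S:frames}, we construct three families of highest weights and deduce Theorems \ref{T:main} and \ref{T:saturation}; see Corollary \ref{C:main}. Section \ref{S:holes} exhibits partitions that do not occur.

Throughout, the ground field is $\CC$ and $n\geq 3$.

\section{The clock-and-shift sections}\label{S:sections}

This section produces a semistable determinantal form in each number $k\leq n^2$ of variables. From it we extract the invariants that will be converted into highest weight vectors in Section \ref{S:frames}.

We first fix notation. Let $M_n$ be the space of $n\times n$ matrices. For $1\leq k\leq n^2$, let $V=\CC^k$, with basis $e_1,\dots,e_k$ and dual basis $x_1,\dots,x_k$, and let $W_k$ be the space of forms of degree $n$ on $V$. Put
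\[
X_k=\overline{\{\det\circ\, y \ :\ y\colon V\to M_n \text{ linear}\}}\subset W_k .
\]
This is an irreducible $\GL(V)$-stable variety, and $X_{n^2}=\Det_n$. A \emph{highest weight vector} of weight $\lambda$ on $X_k$ is a non-zero $p\in\CC[X_k]$ such that
\[
p(F\circ b)=b_{11}^{\lambda_1}\cdots b_{kk}^{\lambda_k}\,p(F)
\qquad\text{for all upper triangular } b\in\GL(V).
\]
By definition, $S=S(\Det_n)$ is the set of weights of highest weight vectors on $X_{n^2}$. It is closed under addition because $X_{n^2}$ is irreducible. Restriction of forms to the span of the first $k$ basis vectors is a dominant map $X_{n^2}\to X_k$, compatible with upper triangular substitutions. Hence the weight of any highest weight vector on $X_k$ lies in $S$. We write $\omega_j$ for the partition with $j$ parts equal to $1$.

Let $\zeta$ be a primitive $n^{th}$ root of unity. Let $C=\diag(1,\zeta,\dots,\zeta^{n-1})$ be the clock matrix, and let $R$ be the cyclic shift matrix, so that $CR=\zeta RC$. The \emph{clock-and-shift matrices} are the products $R^rC^s$ with $r,s\in\ZZ/n$. Conjugation by $C$ and by $R$ defines an action of $\Gamma=(\ZZ/n)^2$ on $M_n$ that preserves the determinant.

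\begin{lemma}\label{L:multfree}
The clock-and-shift matrices form a basis of $M_n$, and $\Gamma$ acts on them by distinct characters.
\end{lemma}
\begin{proof}
Conjugation by $C$ multiplies $R^rC^s$ by $\zeta^r$, and conjugation by $R$ multiplies it by $\zeta^{-s}$. Eigenvectors with distinct characters are linearly independent.
\end{proof}

Choose distinct clock-and-shift matrices $U_1,\dots,U_k$. The corresponding \emph{clock-and-shift section} is
\[
F_0=\det(x_1U_1+\dots+x_kU_k)\in X_k .
\]
To prove that it is semistable, we use the fact that a multiplicity-free stabilizer reduces the Hilbert--Mumford criterion to a single torus. This consequence of Kempf's theorem was formulated by Morrison and Swinarski \cite{MoS}, and Alper, Fedorchuk and Smyth \cite{AFS} applied it to special singular curves to prove generic semistability. We include the short argument.

\begin{prop}\label{P:semistable}
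The form $F_0$ is semistable for the action of $\SL(V)$. In particular, a positive multiple of $\omega_k$ lies in $S$.
\end{prop}
\begin{proof}
Suppose $F_0$ is unstable. By \cite[Theorem 3.4 and Corollary 3.5]{Kempf}, there is a non-empty set of optimal one-parameter subgroups $\rho$ with $\lim_{t\to 0}\rho(t)F_0=0$. They all define the same parabolic subgroup $P$, and they are permuted by conjugation by $P$. Moreover, $P$ depends only on the line $\CC F_0$, and does so equivariantly.

Identify $V$ with $\lspan\{U_1,\dots,U_k\}$. Each element of $\Gamma$, rescaled to lie in $\SL(V)$, preserves $\CC F_0$. It therefore normalizes $P$ and preserves the flag defining $P$. By Lemma \ref{L:multfree}, this flag consists of coordinate subspaces, so $P$ contains the diagonal torus. After conjugating in $P$, we may assume that $\rho$ is diagonal. Its weights on $x_1,\dots,x_k$ sum to zero, so some $x_i$ has non-positive weight. But $x_i^n$ appears in $F_0$ with coefficient $\det U_i\neq 0$, and so $\rho(t)F_0$ does not tend to $0$. This is a contradiction.

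Thus there is an $\SL(V)$-invariant polynomial $\Psi$ on $W_k$, homogeneous of some degree $\delta>0$, with $\Psi(F_0)\neq 0$. It satisfies
\begin{equation}\label{E:invariant}
\Psi(F\circ g)=\det(g)^{n\delta/k}\,\Psi(F)\qquad\text{for all } g\in\End(V),
\end{equation}
so it is a highest weight vector of weight $(n\delta/k)\,\omega_k$ on $X_k$.
\end{proof}

\begin{remark}
The permanent is also $\Gamma$-invariant and is non-zero on every clock-and-shift matrix. So the same proof shows that every partition with at most $n^2$ parts has a multiple that occurs in the orbit closure of the $n\times n$ permanent.
\end{remark}

This argument gives no control over $\delta$. The next proposition shows that every power of $\det(g)$ is attained once we allow auxiliary covectors of bounded degree. We use the Brian\c{c}on--Skoda theorem in the following form (see \cite{LS} and \cite[Section 13.3]{HS}): if $J$ is an ideal in a polynomial ring in $N$ variables over $\CC$ and $D\geq 1$, then the integral closure of $J^{D+N-1}$ is contained in $J^D$.

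\begin{prop}\label{P:BS}
For every integer $a\geq 0$, there is a non-zero regular function $\Phi(F;\eta_1,\dots,\eta_k)$ on $X_k\times (V^*)^k$, homogeneous of some total degree $e<nk^2$ in the $\eta_i$, such that
\begin{equation}\label{E:Phi}
\Phi(F\circ g;\eta_1\circ g,\dots,\eta_k\circ g)=\det(g)^a\,\Phi(F;\eta_1,\dots,\eta_k)
\end{equation}
for all $g\in\GL(V)$.
\end{prop}
\begin{proof}
Let $J\subset\CC[\End(V)]$ be the ideal generated by the coefficients of the form $F_0\circ g$. These are homogeneous of degree $n$ in the $k^2$ entries of $g$. By \eqref{E:invariant}, we have $\det(g)^{n\delta/k}\in J^\delta$. Set $m=\lfloor ak/n\rfloor$. Then $a\delta\geq mn\delta/k$, so $(\det(g)^a)^\delta\in (J^m)^\delta$. Thus $\det(g)^a$ is integral over $J^m$. By the Brian\c{c}on--Skoda theorem,
\[
\det(g)^a\in J^D,\qquad\text{where } D=\max\{0,\,m-k^2+1\}.
\]
The integer $e=ak-nD$ satisfies $0\leq e\leq (n-1)+n(k^2-1)<nk^2$.

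We can therefore write $\det(g)^a$ as a sum of products of $D$ generators of $J$, each multiplied by a form of degree $e$ in the entries of $g$. These entries are the coordinates of the covectors $x_i\circ g$. Hence there is a polynomial $\Phi_0$ on $W_k\times(V^*)^k$, of bidegree $(D,e)$, such that
\[
\Phi_0(F_0\circ g;x_1\circ g,\dots,x_k\circ g)=\det(g)^a .
\]
Let $\Phi$ be the average of $\Phi_0$ over $\SU(k)$. It is $\SL(V)$-invariant and has bidegree $(D,e)$. Since $nD+e=ak$, it satisfies \eqref{E:Phi}. Finally, $\Phi(F_0;x_1,\dots,x_k)=1$, so $\Phi$ is non-zero on $X_k\times(V^*)^k$.
\end{proof}

\section{Frames and highest weight vectors}\label{S:frames}

Since $S$ is closed under addition, Theorem \ref{T:main} will follow once we have enough simple shapes in $S$. Assembling partitions from rectangles with a lengthened first row is a method of \cite{IP,BIP}; here we lengthen three rows. Call a partition \emph{short} if it has at most three parts.

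\begin{theorem}\label{T:blocks}
The monoid $S$ contains the following partitions.
\begin{enumerate}
\item Every $c_1\omega_1+c_2\omega_2+c_3\omega_3$ of size divisible by $n$ with $c_1,c_2\geq 3n^4$ and $c_3\geq 0$.
\item For $4\leq k\leq n^2$, and for every $a\geq 0$ that is even or at least $2nk^3$, a partition $a\omega_k+\mu$ with $\mu$ short and $|\mu|\leq n^2k^4$.
\item For $4\leq j<k\leq n^2$, a partition $\omega_j+2j(k-1)\omega_k+\mu$ with $\mu$ short and $|\mu|\leq nk^3$.
\end{enumerate}
\end{theorem}

Before proving this, we deduce the results stated in the introduction.

\begin{corollary}\label{C:main}
Theorems \ref{T:main} and \ref{T:saturation} hold.
\end{corollary}
\begin{proof}[Proof of Corollary]
Let $\lambda$ be as in Theorem \ref{T:main}, and write $\lambda=\sum_{j=1}^k a_j\omega_j$ with $a_j=\lambda_j-\lambda_{j+1}$. If $k=1$, we take a power of the coefficient of $x_1^n$, which has weight $n\omega_1$. If $k=2$ or $k=3$, part (1) applies.

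Suppose $k\geq 4$. For $4\leq j<k$, let $\epsilon_j\in\{0,1\}$ be the parity of $a_j$, and set
\[
a=a_k-\sum_{j=4}^{k-1}2j(k-1)\epsilon_j\ \geq\ n^{12}-k^3\ \geq\ 2nk^3 .
\]
Add up the elements of $S$ given by (2) for $a\omega_k$ and for each $(a_j-\epsilon_j)\omega_j$ with $4\leq j<k$, together with the elements given by (3) for those $j$ with $\epsilon_j=1$. The result is an element $\sigma=\sum_{j=4}^k a_j\omega_j+\mu$ of $S$, where $\mu$ is short and
\[
|\mu|\leq (k-3)n^2k^4+nk^4\leq (k-2)n^2k^4\leq n^{12}-2n^{10}.
\]
Then $\lambda-\sigma=c_1\omega_1+c_2\omega_2+c_3\omega_3$ with $c_i\geq a_i-|\mu|\geq 3n^4$, and its size is divisible by $n$. It lies in $S$ by (1), so $\lambda\in S$. This proves Theorem \ref{T:main}.

The first assertion of Theorem \ref{T:saturation} follows from Proposition \ref{P:semistable}, since every partition with at most $n^2$ parts is a sum of $\omega_k$'s. For the second, let $\lambda\in\Lambda$, and let $\sigma=c(\omega_1+\dots+\omega_{n^2})$, where $c$ is a large multiple of $n$. By Theorem \ref{T:main}, both $\sigma$ and $\sigma+\lambda$ lie in $S$.
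\end{proof}

We will obtain parts (2) and (3) from functions of a form $F$ and a triple of vectors $z=(z_1,z_2,z_3)$. The \emph{order} of such a function, when it is homogeneous in $z$, is its total degree in $z$. The following lemma is a version of the classical passage from a covariant to its leading coefficient. Write $V_j=\lspan\{e_1,\dots,e_j\}$.

\begin{lemma}\label{L:source}
Let $3\leq j\leq k$ and $a,c\geq 0$. Suppose $P$ is a non-zero regular function of order $r$ on $X_k\times V_j^3$ such that
\begin{equation}\label{E:covariant}
P(F\circ g;g^{-1}z)=\det(g)^a\det(g|_{V_j})^c\,P(F;z)
\end{equation}
for all $g\in\GL(V)$ preserving $V_j$. Then $a\omega_k+c\omega_j+\mu\in S$ for some short partition $\mu$ of size $r$.
\end{lemma}
\begin{proof}
The group $\GL_3$ acts on $V_j^3$ by $z\mapsto z\gamma$, and this commutes with the action of $g$. So the functions of order $r$ satisfying \eqref{E:covariant} form a non-zero polynomial representation of $\GL_3$ of degree $r$. Replacing $P$ by a highest weight vector of this representation, we may assume that
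\[
P(F;z\gamma)=\gamma_{11}^{\mu_1}\gamma_{22}^{\mu_2}\gamma_{33}^{\mu_3}P(F;z)
\]
for upper triangular $\gamma$, where $\mu$ is a short partition of size $r$.

Set $p(F)=P(F;e_1,e_2,e_3)$. The orbit of $(e_1,e_2,e_3)$ under the stabilizer of $V_j$ is dense in $V_j^3$, so $p\neq 0$ by \eqref{E:covariant}. For upper triangular $b\in\GL(V)$, we have
\begin{align*}
p(F\circ b)&=\det(b)^a\det(b|_{V_j})^c\,P(F;be_1,be_2,be_3)\\
&=\det(b)^a\det(b|_{V_j})^c\,b_{11}^{\mu_1}b_{22}^{\mu_2}b_{33}^{\mu_3}\,p(F).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:blocks}(1)]
A general ternary form of degree $n$ is the determinant of an $n\times n$ matrix of linear forms \cite{Dickson}. So $X_3=W_3$, and we may use any highest weight vector on $W_3$. The coefficient of $x_1^n$, the discriminant of $F(x_1,x_2,0)$ and the discriminant of $F$ show that
\[
n\omega_1,\quad n(n-1)\omega_2,\quad n(n-1)^2\omega_3\ \in S .
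\]
Write $F(x_1,x_2,0)=\sum_i\binom{n}{i}f_ix_1^{n-i}x_2^i$, and set $\alpha=(n-2)\omega_1+\omega_2$. The classical seminvariants $f_0f_2-f_1^2$ and $f_0^2f_3-3f_0f_1f_2+2f_1^3$ have weights $2\alpha$ and $3\alpha$. Hence $s\alpha\in S$ for all $s\geq 2$.

Next, consider the determinant of the three linear forms
\[
\partial_1^{n-1}F,\qquad \partial_1^{n-2}\partial_2F,\qquad \partial_1^{n-3}\partial_2^2F .
\]
An upper triangular substitution acts triangularly on these three differential operators. The determinant is non-zero for $F=x_1^n+x_1^{n-2}x_2^2+x_1^{n-3}x_2^2x_3$. It is therefore a highest weight vector of weight
\[
\beta=(3n-5,4,1)=(3n-9)\omega_1+3\omega_2+\omega_3 .
\]

Now write $c_3=q_3\,n(n-1)^2+r$ with $0\leq r<n(n-1)^2$. Since $c_2-3r\geq 2$, we can write $c_2-3r=q_2\,n(n-1)+s$ with $q_2\geq 0$ and $2\leq s\leq n(n-1)+1$. Then
\[
c_1\omega_1+c_2\omega_2+c_3\omega_3=q_3\,n(n-1)^2\omega_3+r\beta+q_2\,n(n-1)\omega_2+s\alpha+c\,\omega_1,
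\]
where $c=c_1-(3n-9)r-(n-2)s\geq 3n^4-(3n-9)n^3-n^3>0$. Comparing sizes shows that $n$ divides $c$. So every term on the right lies in $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:blocks}(2) and (3)]
For $(F,z)\in X_k\times V^3$, consider the symmetric $k\times k$ matrices
\[
Q=\bigl(\partial_i\partial_lF(z_1)\bigr)_{i,l},\qquad
T_s=\bigl(\partial_{z_s}\partial_i\partial_lF(z_1)\bigr)_{i,l}\quad (s=2,3),
\]
regarded as maps $V\to V^*$. Here $\partial_{z_s}$ is the derivative in the direction $z_s$. Set
\[
h=\det Q,\qquad \Theta_s=\adj(Q)\,T_s\in\End(V).
\]
Both $h$ and $\Theta_s$ have order $k(n-2)$. For a word $w$ of length $|w|\leq k-1$ in the letters $2$ and $3$, let $\Theta_w$ be the corresponding product of $\Theta_2$'s and $\Theta_3$'s, and define
\[
\xi_w(F;z)=h^{\,k-1-|w|}\,Q\,\Theta_w z_1\in V^*.
\]
Each $\xi_w$ is polynomial in $(F,z)$, of order
\[
o=k(k-1)(n-2)+n-1\leq nk^2 .
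\]
When $(F,z)$ is replaced by $(F\circ g,g^{-1}z)$, the matrices $Q$ and $T_s$ become $g^{\top}Qg$ and $g^{\top}T_sg$. So $h$ becomes $\det(g)^2h$, and $\Theta_s$ becomes $\det(g)^2g^{-1}\Theta_sg$. It follows that
\begin{equation}\label{E:frame}
\xi_w(F\circ g;g^{-1}z)=\det(g)^{2(k-1)}\;\xi_w(F;z)\circ g .
\end{equation}
We show in Lemma \ref{L:frame} below that the $\xi_w$ span $V^*$ at some point of $X_k\times V_3^3$. They then do so on a dense open subset of $X_k\times V^3$.

For (2), let $a'\geq 0$, and let $\Phi$ and $e$ be given by Proposition \ref{P:BS} for the exponent $a'$. Since $X_k\times V^3$ is irreducible, it has a point $(F,z)$ at which the $\xi_w$ span $V^*$ and $\Phi(F;\,\cdot\,)$ is not identically zero. We can therefore choose linear combinations $\eta_1,\dots,\eta_k$ of the $\xi_w$, with constant coefficients, such that $\Phi(F;\eta_1,\dots,\eta_k)\neq 0$ at this point. Also $h\neq 0$ there, because the $\xi_w$ lie in the image of $Q$. Hence
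\[
P(F;z)=h^{(k-1)(nk^2-e)}\,\Phi\bigl(F;\eta_1(F;z),\dots,\eta_k(F;z)\bigr)
\]
is a non-zero regular function on $X_k\times V^3$. It is homogeneous in $z$, of order at most $(nk^2-e)o+eo\leq n^2k^4$. By \eqref{E:Phi} and \eqref{E:frame}, it satisfies \eqref{E:covariant} with $j=k$, $c=0$ and
\[
a=a'+2(k-1)nk^2 .
\]
Lemma \ref{L:source} now gives (2) for every $a\geq 2(k-1)nk^2$. If $a$ is even and smaller than this, we apply the lemma to $h^{a/2}$ instead. Its order is at most $(k-1)nk^2\cdot k(n-2)\leq n^2k^4$.

For (3), take the point of $X_k\times V_3^3\subset X_k\times V_j^3$ given by Lemma \ref{L:frame}. There are words $w_1,\dots,w_j$ such that, at this point, the covectors $\xi_{w_i}$ restrict to a basis of $V_j^*$. Hence
\[
P(F;z)=\det\bigl(\xi_{w_i}(F;z)(e_l)\bigr)_{1\leq i,l\leq j}
\]
is a non-zero function on $X_k\times V_j^3$, of order $jo\leq nk^3$. By \eqref{E:frame}, it satisfies \eqref{E:covariant} with $a=2j(k-1)$ and $c=1$. We conclude by Lemma \ref{L:source}.
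\end{proof}

It remains to find one determinantal form at which the covectors $\xi_w$ contain a frame.

\begin{lemma}\label{L:frame}
Suppose $3\leq k\leq n^2$. There is a point $(F,z)\in X_k\times V_3^3$ at which the covectors $\xi_w$ with $|w|\leq k-1$ span $V^*$.
\end{lemma}
\begin{proof}
Let $I\in M_n$ be the identity matrix. The second and third derivatives of the determinant at $I$ are
\begin{align*}
q(u,v)&=\tr u\,\tr v-\tr(uv),\\
t(u,v,y)&=\tr u\,\tr v\,\tr y-\tr u\,\tr(vy)-\tr v\,\tr(uy)-\tr y\,\tr(uv)\\
&\qquad+\tr(uvy)+\tr(vuy).
\end{align*}
Both are real on Hermitian matrices. We have $q(I,I)>0$, the orthogonal complement of $I$ consists of the traceless matrices, and $q$ is negative definite on traceless Hermitian matrices. So $q$ is non-degenerate on every subspace of $M_n$ spanned by $I$ and other Hermitian matrices, and in particular on $M_n$.

Define $\theta_u\in\End(M_n)$ by $q(\theta_uv,y)=t(u,v,y)$. If $u$ and $v$ are Hermitian, so is $\theta_uv$. The formulas above give
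\begin{equation}\label{E:Jordan}
\theta_uI=(n-2)u,\qquad
\theta_uv\equiv(\tr u)v+(\tr v)u-(uv+vu)\mod \CC I .
\end{equation}
Let $A=\diag(2,4,\dots,2^n)$. Let $B$ be the Hermitian matrix with zero diagonal and with $B_{ij}=-B_{ji}=\sqrt{-1}$ for $i<j$.

\subsubsection*{Step 1: The vector $I$ generates $M_n$ under $\theta_A$ and $\theta_B$}
Let $U\subset M_n$ be a subspace that contains $I$ and is stable under $\theta_A$ and $\theta_B$. By \eqref{E:Jordan}, it contains $A$ and $B$, and it is stable under $v\mapsto Av+vA$ and $v\mapsto Bv+vB$. The numbers $2^i+2^j$ with $i\leq j$ are distinct, so the eigenspaces of the first operator are the spaces $P_{ij}=\lspan\{E_{ij},E_{ji}\}$ spanned by matrix units. Thus $U$ contains the $P_{ij}$-component of each of its elements.

From $I\in U$ we get $E_{ii}\in U$ for all $i$. For $i\neq j$, the $P_{ij}$-component of $BE_{ii}+E_{ii}B$ is $B_{ij}(E_{ij}-E_{ji})$, so $u_{ij}=E_{ij}-E_{ji}$ lies in $U$. Given $i\neq l$, choose $j\notin\{i,l\}$, which is possible as $n\geq 3$. The $P_{il}$-component of $Bu_{ij}+u_{ij}B$ is $B_{jl}(E_{il}+E_{li})$. Hence $P_{il}\subset U$, and $U=M_n$.

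\subsubsection*{Step 2: Choice of the section}
Set $v_1=I$, $v_2=\theta_AI$ and $v_3=\theta_BI$. These are linearly independent. Suppose $v_1,\dots,v_i$ have been chosen, with $3\leq i<k$. By Step 1, their span is not stable under both $\theta_A$ and $\theta_B$. We choose $v_{i+1}$ outside this span and of the form $\theta_Av_l$ or $\theta_Bv_l$ with $l\leq i$. Each $v_i$ is Hermitian, so $q$ is non-degenerate on $L=\lspan\{v_1,\dots,v_k\}$.

Identify $V$ with $L$ by $e_i\mapsto v_i$, and take $F=\det|_L$ and $z=(I,A,B)\in V_3^3$. Then $Q$ is the matrix of $q|_L$, so $h\neq 0$. If both $v$ and $\theta_Av$ lie in $L$, then $Q\theta_Av=T_2v$, that is, $\Theta_2v=h\,\theta_Av$. The same holds for $\theta_B$ and $\Theta_3$. By induction on $i$, there is a word $w_i$ of length at most $i-1$ with $\Theta_{w_i}z_1=h^{|w_i|}v_i$. The covectors $\xi_{w_i}=h^{k-1}Qv_i$ form a basis of $V^*$.
\end{proof}

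\section{Non-occurrence results}\label{S:holes}

By Theorem \ref{T:saturation}, a partition in $\Lambda$ that does not occur is a hole of $S$, meaning an element of the saturation that is not in $S$. Theorem \ref{T:main} confines the holes with $k$ parts to the neighborhoods of four walls. We now exhibit holes that are close to the third wall, or to the last, and arbitrarily far from the other three.

We use a standard fact. If $p$ is a highest weight vector of weight $\lambda$ and $\lambda_{r+1}=\dots=\lambda_k$, then $p$ is a semi-invariant, with character $\det^{\lambda_k}$, of the group $\GL_{k-r}$ acting on $e_{r+1},\dots,e_k$.

\begin{theorem}\label{T:holes}
The following partitions do not lie in $S$.
\begin{enumerate}
\item $a\omega_{n^2}+\mu$, where $n\equiv 2,3 \bmod 4$, $a$ is odd, and $\mu$ has at most two parts.
\item $\omega_k+\mu$, where $\binom{n+1}{2}+3<k\leq n^2$ and $\mu$ is short.
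\end{enumerate}
\end{theorem}
\begin{proof}
(1) Suppose $p$ is a highest weight vector of this weight on $X_{n^2}$. Then $p(F\circ g)=\det(g)^ap(F)$ for every $g$ fixing $e_1$ and $e_2$. Choose a general isomorphism $y\colon V\to M_n$, so that $F=\det\circ\,y$ has $p(F)\neq 0$. There are $u,v\in\SL_n$ such that $u\,y(e_1)\,v$ and $u\,y(e_2)\,v$ are diagonal. Replacing $y$ by $u\,y(\cdot)\,v$ does not change $F$, so we may assume that $y(e_1)$ and $y(e_2)$ are diagonal.

Let $\tau$ be the transposition map of $M_n$, and let $g=y^{-1}\tau y$. Then $g$ fixes $e_1$ and $e_2$, and $F\circ g=F$. Also $\det g=(-1)^{n(n-1)/2}=-1$. Hence $p(F)=-p(F)$, a contradiction.

(2) A highest weight vector $p$ of this weight is a linear combination of monomials of weight $\omega_k+\mu$ in the coefficients of $F$. It is alternating under permutations of the indices $4,\dots,k$, so it equals its own antisymmetrization. It therefore suffices to show that each such monomial is fixed by a transposition of these indices.

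Each of these indices appears in exactly one factor of the monomial, and with exponent one. If two of them appear in the same factor, we are done. Otherwise, each index $i\geq 4$ appears through the coefficient of $x_im_i$, where $m_i$ is a monomial of degree $n-1$ in $x_1,x_2,x_3$. There are only $\binom{n+1}{2}<k-3$ such monomials, so $m_i=m_l$ for some $i\neq l$. The transposition of $i$ and $l$ then fixes the monomial.
\end{proof}

In both families the gaps of $\mu$ can be arbitrarily large, and the size can be made divisible by $n$. The second family is non-empty for every $n\geq 4$.

\begin{remark}[Stretching factors]
Suppose $\lambda$ has at most $n^2$ parts and $\lambda_1>\lambda_2>\lambda_3>\lambda_4$. Then Theorem \ref{T:main} gives $N\lambda\in S$ for every $N\geq n^{12}$ such that $n$ divides $N|\lambda|$. For comparison, the unconditional stretching factor obtained in \cite{BHI}, for partitions with at most $n$ parts, is bounded by $2n^{n^2-2n}$. For a partition such as $\omega_k$ with $k\geq 4$, Theorem \ref{T:saturation} shows that some multiple occurs, but our method does not give a polynomial bound on that multiple.
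\end{remark}

\end{document}
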